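# Betti numbers over Gorenstein rings: oscillation, and transcendence in codimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a module over a standard graded artinian Gorenstein algebra with Betti numbers $b+1,b,b,b+1,b,b,\dots$. Thus bounded Betti sequences need not be eventually constant, and Betti sequences need not be eventually non-decreasing. This answers questions of Ramras and Avramov. More generally, we determine all periodic Betti sequences up to affine rescaling. We also construct Gorenstein rings of codimension five with transcendental Poincaré series. Five is the least possible codimension.

## 1. Introduction

Let $R$ be a commutative noetherian local ring with residue field $k$, and let $M$ be a finitely generated $R$-module. Put
$$\beta_n(M)=\dim_k\operatorname{Tor}^R_n(M,k),\qquad P^R_M(t)=\sum_n\beta_n(M)t^n,\qquad P_R=P^R_k.$$
The same notation is used for graded algebras.

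Anick [An] showed that $P_R$ can be transcendental, and Bøgvad [Bø] gave a Gorenstein example. Löfwall, Lundqvist and Roos [LLR] gave an example that is a Gorenstein numerical semigroup ring. These results raise two problems. What regularity do Betti sequences retain when rationality fails? And in which codimension does rationality first fail?

### Regularity

The two basic questions are the following; see [Av2, §4.3] and [MP].

* (Ramras [Ra], 1980.) Is every bounded Betti sequence eventually constant?
* (Avramov [Av1], 1984.) Is every Betti sequence eventually non-decreasing?

Positive answers are known for complete intersections [Ei, AGP], for rings with $\mathfrak m^3=0$ [Les], for Golod rings (see [Av2]), and for rings of small codepth or small multiplicity [Su, GP]. Gasharov and Peeva [GP] constructed modules of arbitrary period, but these have constant Betti numbers. For arbitrary local rings, Kimura [Ki] recently proved that, when $M$ has infinite projective dimension, $\beta_{n+1}/\beta_n$ eventually lies between two positive constants depending only on $R$.

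Both questions have a negative answer, even for linear resolutions over Gorenstein algebras. **Throughout, $k$ is an infinite field** of any characteristic.

**Theorem A.** *Let $p\ge3$, and let $(a_n)$ be a $p$-periodic sequence of integers. If $p$ is even, assume*
$$\sum_{n=0}^{p-1}(-1)^na_n=0.\tag{1}$$
*Then there are positive integers $b,m$, a standard graded artinian Gorenstein $k$-algebra $G$, and a graded $G$-module $M$ with a linear, $p$-periodic minimal free resolution, such that*
$$\beta_n(M)=b+ma_n\qquad\text{for all }n\ge0.$$
*If $p$ is odd, one can take $m=1$.*

Condition (1) is necessary over every local ring. Indeed, localize at a minimal prime, and let $\ell$ and $\ell_n$ be the lengths of the ring and of the $n$-th syzygy. Then $\ell_n+\ell_{n+1}=\ell\beta_n$. So the $\ell_n$ are bounded, and this forces (1).

**Corollary.** *For every $d\ge1$ there is a module over an artinian Gorenstein ring with $\beta_n=(\gamma_n+o(1))n^{d-1}$, where $(\gamma_n)$ is positive, $3$-periodic and non-constant. In particular $\beta_{n+1}<\beta_n$ infinitely often, and neither $\beta_{n+1}/\beta_n$ nor $\beta_n/n^{d-1}$ converges.*

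*Proof.* Apply Theorem A to $1,0,0,1,0,0,\dots$ and take $d$-th tensor powers of $G$ and $M$ over $k$. The Poincaré series is $\bigl(b/(1-t)+1/(1-t^3)\bigr)^d$. It has a pole of order exactly $d$ at each cube root of unity, and it dominates $(1-t)^{-d}$ coefficientwise. ∎

### Codimension

The series $P_R$ is rational when $\operatorname{edim}R-\operatorname{depth}R\le3$, and when $R$ is Gorenstein of codimension at most $4$ [JKM, AKM]. Roos [Ro] showed that the first bound is sharp, by a transcendental example of embedding dimension $4$.

For Gorenstein rings, [LLR] obtained an artinian example of embedding dimension $11$ and suggested that it might be the smallest. The true minimum is $5$. Moreover, the Hilbert series of every quadratic algebra already appears there.

**Theorem B.** *Let $\Gamma$ be a quadratic associative $k$-algebra with $n\ge1$ generators and Hilbert series $\Gamma(t)$. Put*
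$$\Phi(t)=(1+t^{-1})(1-nt^3)^2\bigl(\Gamma(t^3)-1\bigr).$$
*There are a finite reduced subscheme of $\mathbb P^4_k$, with homogeneous coordinate ring $S$, and a standard graded artinian Gorenstein $k$-algebra $G$ of embedding dimension $5$, such that*
$$\frac{(1+t)^5}{P_S(t)}+\Phi(t)\qquad\text{and}\qquad\frac{(1+t)^5}{P_G(t)}+\Phi(t)$$
*are polynomials. For suitable $\Gamma$, both $P_S$ and $P_G$ are transcendental.*

By the rationality results above, neither $\mathbb P^4$ nor the embedding dimension $5$ can be lowered.

Sections 2 and 3 are independent, and each has its own notation.

## 2. Proof of Theorem A

We start with a periodic direct sum $F$ of shifted Koszul complexes. We tensor it with modules whose Koszul homology lies only in their lowest and highest degrees. A deformation of a trivial extension makes the first kind of homology cancel the second, provided the dimensions match. Pure resolutions supply enough modules to match them.

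### 2.1. A positivity lemma

Put $g=T^p-1$ if $p$ is odd, and $g=(T^p-1)/(T+1)$ if $p$ is even. Let
$$\Lambda=\mathbb Z[T]/(g),\qquad \xi=1+T.$$
Then $T$ is a unit of $\Lambda$, the map $T\mapsto T^{-1}$ is an automorphism, and $\xi$ is a unit of $\Lambda_{\mathbb Q}$.

Let $T$ act on two-sided sequences by $(Tc)_n=c_{n-1}$. The sequences allowed in Theorem A are exactly the integer sequences killed by $g$. They include the constants.

A finite subset of a real vector space *positively spans* it if every vector is a non-negative combination of the subset. This property is stable under small perturbations.

**Lemma 1.** *For all large $L$, the elements $1,\xi,\dots,\xi^L,-T\xi^L$ positively span $\Lambda_{\mathbb R}$.*

*Proof.* Otherwise, for infinitely many $L$ there is a linear functional $\phi^L$ of norm one that is non-negative on these elements. Pass to a subsequence converging to some $\phi\neq0$. Write $\phi(h)=\sum_\zeta\phi_\zeta h(\zeta)$, summed over the roots $\zeta$ of $g$.

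Since $|1+\zeta|<2$ for $\zeta\ne1$, we have $\phi_1=\lim2^{-L}\phi^L(T\xi^L)\le0$. Also $\phi(\xi^s)\ge0$ for all $s$, which gives $\phi_1\ge0$. Hence
$$\sum_{s\ge0}\phi(\xi^s)z^s=\sum_{\zeta\ne1}\frac{\phi_\zeta}{1-(1+\zeta)z}.$$
This series has non-negative coefficients. It has no real pole, because $-1$ is not a root of $g$. By Pringsheim's theorem it has no pole at all. So $\phi=0$, a contradiction. ∎

Fix such an $L\ge p$ and put $e=2L$. Let $P=k[x_1,\dots,x_e]$, let $\mathfrak n=(x_1,\dots,x_e)$, and let $K$ be the Koszul complex on the variables.

### 2.2. Blocks

For a graded $P$-module $N$, the differential of $K\otimes N$ maps $\bigwedge^lk^e\otimes N_i$ to $\bigwedge^{l-1}k^e\otimes N_{i+1}$. We call $i$ the *level*. We use the same term for any linear complex tensored with a graded module.

A *block* on $[i,j]$, where $1\le i<j$, is a finite-dimensional graded $P$-module $N=N_i\oplus\dots\oplus N_j$ whose Koszul homology lies in levels $i$ and $j$. Its *head* $N_i$ and its *tail* $N_j$ are allowed to be zero. Its *width* is $j-i$.

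Let $u,v\in\mathbb Z[T]$ be the generating polynomials, by homological degree, of the Koszul homology in levels $i$ and $j$. The *defect* of the block is
$$\delta(N)=u\,q^{i+1}-Tv\,q^j\ \in\ q^2\Lambda[q].$$

We use three elementary facts.

**(a)** The module $k$ is a block on $[i,i+1]$ in two ways: as a head, with defect $\xi^eq^{i+1}$, and as a tail, with defect $-T\xi^eq^{i+1}$.

**(b)** The graded dual of a block, shifted to the same interval, is a block. By self-duality of $K$, it has $u^\vee=T^ev(T^{-1})$ and $v^\vee=T^eu(T^{-1})$.

**(c)** Taking Euler characteristics in each internal degree gives, in $\mathbb Z[T]$,
$$u+(-T)^{j-i}v=\xi^e\sum_r\dim N_r\,(-T)^{r-i}.$$

**Proposition 2.** *For all large $J$, the additive monoid $\mathcal G$ generated by the defects of the blocks of width at most $J$ is a group. It contains $\xi^e\Lambda q^2$.*

*Proof.* We use the existence of pure resolutions, proved over every field by Eisenbud and Schreyer [ES]. For any integers $d_0<\dots<d_e$, there is a nonzero graded $P$-module of finite length whose $l$-th free module is generated in degree $d_l$. By Herzog and Kühl [HK], its Betti numbers are proportional to $\prod_{r\ne l}|d_r-d_l|^{-1}$.

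For $L\le s<e$, take the degree sequence
$$(0,1,\dots,s,\ s+1+J,\dots,e+J).$$
The corresponding module lives in degrees $0,\dots,J$. After a shift, it is a block on $[i,i+J]$ for any chosen $i\ge1$. Up to a common positive factor, its Betti numbers are
$$\frac{J^{-(e-s)}(1+o(1))}{l!\,(s-l)!}\quad(l\le s),\qquad\qquad O(J^{-s-1})\quad(l>s).$$
Since $e-s<s+1$, a positive multiple of $(u,-Tv)$ tends to $(\xi^s,0)$ as $J\to\infty$.

Let $\sigma(h)=-T^{e+1}h(T^{-1})$. This is a linear automorphism of $\Lambda_{\mathbb R}$ that interchanges $\xi^e$ and $-T\xi^e$. By (b), the dual blocks give the limits $(0,\sigma(\xi^s))$. By (a), the elements $\xi^e$ and $-T\xi^e$ are available in either coordinate.

By Lemma 1, the elements $\xi^L,\dots,\xi^e,-T\xi^e$ positively span $\Lambda_{\mathbb R}$. So do their images under $\sigma$. Hence, for large $J$, the defects just listed positively span $\Lambda_{\mathbb R}q^{i+1}\oplus\Lambda_{\mathbb R}q^{i+J}$, for every $i\ge1$.

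These defects are integral, so every element of $q^2\Lambda[q]$ has a positive integer multiple in $\mathcal G$. If $\delta\in\mathcal G$ and $-r\delta\in\mathcal G$ with $r\geq1$, then $-\delta=(r-1)\delta-r\delta\in\mathcal G$. Thus $\mathcal G$ is a group.

Now assume $J\ge p$ and fix $1\le w<p$. For $0\le r\le e$, the module
$$P/\bigl((x_{r+1},\dots,x_e)+\mathfrak n^{w+1}\bigr),$$
shifted by one, is a block on $[1,w+1]$ with $u=\xi^{e-r}$. Its dual has $v=T^r\xi^{e-r}$. These last polynomials form a $\mathbb Z$-basis of the polynomials of degree at most $e$.

So some integer combination of the dual blocks has $v=T^{e-p}(T^p-1)$. By (c), it has $u+(-T)^wv=\xi^eh_w$, where $h_w\in\mathbb Z[T]$ has degree $w$ and leading coefficient $\pm1$. Since $v=0$ in $\Lambda$, its defect is $\xi^eh_wq^2$. Finally $\xi^eq^2\in\mathcal G$ by (a), and $1,h_1,\dots,h_{p-1}$ generate $\Lambda$ as a group. ∎

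Fix such a $J\ge p$. From now on, all blocks have width at most $J$, so they are killed by $\mathfrak n^{J+1}$.

### 2.3. The complex

Since $\xi$ is a unit in $\Lambda_{\mathbb Q}$, there are an integer $m>0$ and an integer sequence $c$ killed by $g$ such that $\xi^ec-ma$ is constant. For odd $p$ we can take $m=1$, because $\xi$ is a unit in $\mathbb Z[T]/(1+T+\dots+T^{p-1})$. Adding a large constant to $c$, we obtain
$$c_n>0,\qquad \beta:=\xi^ec=b+ma,\qquad b>0.$$

Let $F$ be the direct sum, over $n\in\mathbb Z$, of $c_n$ copies of $K$ shifted to start in homological degree $n$, with no change of signs. Then $F_n=V_n\otimes P$ with $\dim V_n=\beta_n\ge2$. The differentials $d_n$ are $p$-periodic matrices of linear forms.

For $n\in\mathbb Z/p$, let $X_n$ be a $\beta_{n-1}\times\beta_n$ matrix of new variables of degree one. Put
$$B=k[X_n:n\in\mathbb Z/p]\big/\bigl(\text{entries of all }X_nX_{n+1}\bigr).$$
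The matrices $X_n$ define a linear complex $\mathcal F$ over $B$. The surjection $B\to P$, $X_n\mapsto d_n$, takes $\mathcal F$ to $F$.

**Lemma 3.** *The complex $\mathcal F$ is exact in levels $0$ and $1$.*

*Proof.* Level $0$ is clear. Let $y$ be a column of linear forms with $X_ny=0$ in $B$. The ring $B$ has a separate grading for each matrix, so we may assume that $y$ involves only one matrix $X_r$. Since $p\ge3$, the following cases are distinct.

If $r\notin\{n-1,n,n+1\}$, there are no relations in the relevant multidegree, and $y=0$.

If $r=n$, there are again no relations. So $y$ is a linear Koszul syzygy of each row of $X_n$, and its entries involve only the variables of that row. There are at least two rows, so $y=0$.

If $r=n-1$, the first entry of $X_ny$ is a scalar combination of the entries of $X_{n-1}X_n$. It involves no variable from the second row of $X_n$. So the combination is trivial, and $y=0$.

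If $r=n+1$, the first entry of $X_ny$ is a scalar combination of the entries in the first row of $X_nX_{n+1}$. Comparing coefficients shows that $y$ is the same combination of the columns of $X_{n+1}$. ∎

Now form the graded quotient algebra of $B$
$$A=k\oplus B_1\oplus B_2\oplus P_3\oplus\dots\oplus P_{J+1}.$$
The subspace $Z_A=\ker(B_2\to P_2)\oplus P_{J+1}$ lies in the socle of $A$. Every block is an $A$-module killed by $Z_A$.

The complex $F$ is exact in positive levels. Together with Lemma 3, this shows that $\mathcal F\otimes A$ has homology only in levels $2$ and $J+1$. A cycle in level $2$ maps to a boundary in $F$. Therefore **every homology class of $\mathcal F\otimes A$ has a representative in $V\otimes Z_A$**.

To count these classes, let $u_0,v_0$ be the polynomials of the block $N^0=\mathfrak n/\mathfrak n^{J+2}$ on $[1,J+1]$. In level $J+1$, the homology of $\mathcal F\otimes A$ has dimension sequence $v_0c$. In level $2$ and homological degree $n$, the cycles and the boundaries have dimensions
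$$\beta_n(\dim B_2-\dim P_2)+e\beta_{n+1}-(u_0c)_{n+1}\qquad\text{and}\qquad\beta_{n+1}\dim B_1-\beta_{n+2}.$$
So the homology in level $2$ has dimension sequence $v'c$, where
$$v'=\xi^e\eta-T^{-1}u_0,\qquad \eta=(\dim B_2-\dim P_2)-(\dim B_1-e)T^{-1}+T^{-2}.$$
Define
$$\delta(A)=-Tv'q^2-Tv_0q^{J+1}=\delta(N^0)-T\xi^e\eta\,q^2.$$
By Proposition 2, $-\delta(A)\in\mathcal G$. Hence there are blocks $N^1,\dots,N^r$ with
$$\delta(A)+\delta(N^1)+\dots+\delta(N^r)=0.\tag{2}$$

### 2.4. The ring

Let $R^0=A\ltimes(N^1\oplus\dots\oplus N^r)$ be the trivial extension, with maximal ideal $\mathfrak m$. Let $U$ be the sum of the heads of these blocks. Let $Z$ be the sum of $Z_A$ and their tails.

Then $\mathfrak mZ=0$. The projections $\rho:R^0\to B_1$ and $\pi:R^0\to U$ both kill $\mathfrak m^2+Z$.

For a degree-preserving linear map $\mu:B_1\otimes U\to Z$, define a new product on $\mathfrak m$ by
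$$y*y'=yy'+\mu(\rho y\otimes\pi y')+\mu(\rho y'\otimes\pi y).$$
This product is commutative. It is associative because $(y*y')*y''=yy'y''$. So we obtain a positively graded artinian $k$-algebra $R^\mu$ that contains $A$ as a subalgebra.

**Proposition 4.** *The complex $\mathcal F\otimes R^\mu$ is exact for all $\mu$ in a nonempty Zariski open set.*

*Proof.* By periodicity, exactness amounts to finitely many open rank conditions. So it suffices to find one $\mu$.

The subspace $R'=\ker\pi$ is an $A$-submodule of $R^\mu$, and its module structure does not depend on $\mu$. The quotient is $U$, on which $A_+$ acts trivially. Thus $\mathcal F\otimes R^\mu$ is exact if and only if all connecting maps
$$\kappa^\mu_n:V_n\otimes U\longrightarrow H_{n-1}(\mathcal F\otimes R')$$
are bijective.

We have $\kappa_n^\mu=\kappa_n^0+[\theta_n]$. Here, in the standard bases $(\epsilon_j)$,
$$\theta_n:V_n\otimes U\to V_{n-1}\otimes Z,\qquad \epsilon_j\otimes y\mapsto\sum_i\epsilon_i\otimes\mu\bigl((X_n)_{ij}\otimes y\bigr).$$
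The entries of the $X_n$ form a basis of $B_1$. So the maps $\theta_n$, for $n\in\mathbb Z/p$, can be *arbitrary* linear maps that raise the level by one.

The kernel of $\kappa_n^0$ is the homology of $\mathcal F\otimes R^0$ lying in the heads of the blocks. The cokernel of $\kappa^0_n$ is the remaining homology, in homological degree $n-1$. It is represented in $V_{n-1}\otimes Z$.

Apply the coefficient of $q^{i+1}$ in (2) to the sequence $c$. The result is
$$\dim(\ker\kappa^0_n)_{\text{level }i}=\dim(\operatorname{coker}\kappa_n^0)_{\text{level }i+1}\qquad\text{for all }n,i.$$
Choose $\theta_n$ to vanish on a graded complement of $\ker\kappa^0_n$ and to lift an isomorphism $\ker\kappa_n^0\to\operatorname{coker}\kappa_n^0$. Then $\kappa_n^\mu$ is bijective. ∎

This already answers the questions of Ramras and Avramov. It remains to make the ring Gorenstein and standard graded.

### 2.5. End of the proof

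Consider the dual complex $\mathcal F^*$. It is given by the transposed generic matrices over the same ring $B$. Over $P$ it becomes a sum of Koszul complexes with multiplicities $c^*_n=c_{-n-e}$, and $c^*$ is killed by $g$. The polynomials entering (2) are unchanged. Hence Proposition 4 also applies to $\mathcal F^*$, with the same family of rings $R^\mu$.

Since $k$ is infinite, we can choose $R=R^\mu$ such that both $\mathcal F\otimes R$ and $\mathcal F^*\otimes R$ are exact.

Let $E=\operatorname{Hom}_k(R,k)$, shifted into positive degrees. The complex $\mathcal F\otimes E$ is the $k$-dual of $\mathcal F^*\otimes R$, so it is exact. Therefore $\mathcal F$ is exact over the artinian Gorenstein algebra $G_0=R\ltimes E$.

Let $y_1,\dots,y_h$ be homogeneous algebra generators of $G_0$, of positive degrees $w_1,\dots,w_h$. Put
$$G=G_0[z_1,\dots,z_h]/(z_1^{w_1}-y_1,\dots,z_h^{w_h}-y_h),\qquad\deg z_i=1.$$
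The algebra $G$ is standard graded, artinian, Gorenstein, and free over $G_0$. Thus $\mathcal F\otimes G$ is an exact, linear, $p$-periodic complex of free modules. Its part in non-negative degrees is the minimal free resolution of $M=\operatorname{coker}(X_1\otimes G)$. So $\beta_n(M)=b+ma_n$. ∎

## 3. Proof of Theorem B

We construct points whose Koszul homology algebra encodes the relations of $\Gamma$. We then divide their coordinate ring by a canonical ideal.

Write
$$\Gamma=k\langle\xi_1,\dots,\xi_n\rangle\Big/\Bigl(\sum\lambda_{ij}\xi_i\xi_j:\ \lambda\in\mathcal R\Bigr),$$
where $\mathcal R$ is a space of $n\times n$ matrices.

### 3.1. Three arrangements of planes

Choose distinct scalars $\varepsilon_0,\dots,\varepsilon_{2n}$, and a scalar $\tau$ different from all $\varepsilon_l-\varepsilon_i-\varepsilon_j$. In $Q=k[x,y,z,w,s]$ put
$$(u_1,v_1)=(x,y),\qquad(u_2,v_2)=(z,w),\qquad(u_3,v_3)=(x+z+\tau s,\ y+w).$$

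For $c=1,2,3$, let $\Sigma_c\subset\mathbb P^4$ be the union of the planes $u_c=\varepsilon_is,\ v_c=\varepsilon_js$ with $i+j\le2n$. Let $\Sigma_c^+$ be the union of those with $\lfloor i/2\rfloor+\lfloor j/2\rfloor<n$. Their ideals $J_c\subset J_c^+$ are the standard Cohen–Macaulay liftings of monomial ideals. Modulo $s$ they become
$$\bar J_c=(u_c,v_c)^{2n+1}\ \subset\ \bar J_c^+=(u_c^2,v_c^2)^n.$$
The top component $E_c$ of $k[u_c,v_c]/(u_c^2,v_c^2)^n$ has degree $2n$ and basis $u_c^{2i-1}v_c^{2(n-i)+1}$, for $1\le i\le n$. Call these bases $\gamma_i$, $\alpha_i$, $\beta_i$ for $c=1,2,3$ respectively.

The sets $X_{cc'}=\Sigma_c^+\cap\Sigma_{c'}^+$ are finite product sets in the chart $s=1$. They are pairwise disjoint by the choice of $\tau$. Let $X_*$ be their union. We evaluate forms on $X_*$ by setting $s=1$.

Let $\mathcal L$ be the space of functions on $X_*$ that are polynomials of degree $<4n$ on each $X_{cc'}$. Filtering by degree gives
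$$k^{X_*}/\mathcal L=\mathcal E:=\bigoplus_{c<c'}E_c\otimes E_{c'}.$$
Define
$$U=\Bigl\{\sum\mu_{ij}(\alpha_i\gamma_j+\beta_j\gamma_i):\ \mu\in\mathcal R^\perp\Bigr\}\subset\mathcal E.$$

Choose $r\ge4$ and functions $h_1,\dots,h_{r-1}$ on $X_*$, zero on $X_{23}$, whose classes span $U$. By adding constants on $X_{12}\cup X_{13}$, we make them nowhere zero there.

### 3.2. The points

Take a large integer $m>12n+2$, and put $m'=m+4n-1$. We choose forms $\chi_j,\varphi_j,\psi_j$ for $1\le j\le r$. They have degree $m$, except that $\chi_1,\varphi_1,\psi_r$ have degree $m'$. Their values are prescribed as follows:

* on $X_{12}$: $\psi_1=0$ and $\psi_{j+1}\cdots\psi_r=h_j$ for $0<j<r$, while all $\chi_j,\varphi_j$ equal $1$;
* on $X_{13}$: $\varphi_r=0$ and $\varphi_1\cdots\varphi_j=h_j$ for $0<j<r$, while all $\chi_j,\psi_j$ equal $1$;
* on $X_{23}$: $\chi_1=0$, and all other forms equal $1$.

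In large degree, the forms vanishing on $X_*$ embed its complement. So Bertini's theorem lets us choose the $3r$ forms successively such that, away from $X_*$, every subfamily meets transversally on each of the following: $\mathbb P^4$, the hyperplane $s=0$, the planes of the $\Sigma_c$, and the lines at infinity of those planes. At each point of $X_*$ exactly one of the forms vanishes.

Put
$$g_1=\prod\chi_j,\qquad g_2=\prod\varphi_j,\qquad g_3=\prod\psi_j,\qquad f_j=\varphi_1\cdots\varphi_j\psi_{j+1}\cdots\psi_r\quad(0\le j\le r).$$
The $g_c$ have degree $d=rm+4n-1$. Set $N=2d+4n$. On $X_*$, the form $g_cg_{c'}$ is the indicator function of $X_{cc'}$. For $0<j<r$, the form $g_1f_j$ has degree $N-1$ and restricts to $h_j$.

Let $Y_0,Y_1,Y_2,Y_3$ be defined by the ideals
$$(g_1,g_2,g_3),\qquad J_1+(f_0,\dots,f_r),\qquad J_2+(g_1,g_3),\qquad J_3+(g_1,g_2).$$
All four are Cohen–Macaulay. For $Y_1$ this is the Hilbert–Burch theorem over $Q/J_1$. Indeed, the $f_j$ are the maximal minors of a bidiagonal $r\times(r+1)$ matrix, and they include the regular sequence $f_r=g_2$, $f_0=g_3$.

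By transversality the four schemes are generically reduced, so the ideals are radical. The scheme $Y_0$ is a curve disjoint from the $\Sigma_c$. The other three are finite. No component lies in $s=0$.

Let $Y=Y_0\cup\dots\cup Y_3$. For $c\ge1$, a form $\sum g_cp_c$ vanishes on $Y_c$ exactly when $p_c$ does. Hence
$$I(Y)=\sum_cg_cJ_c+(g_1g_2,g_1g_3,g_2g_3)+(g_1f_1,\dots,g_1f_{r-1}).\tag{3}$$

Put $Z=Y\cup X_*$. Its ideal contains $g_cJ_c$ and $g_cg_{c'}(J_c^++J_{c'}^+)$. By (3), it agrees with $\sum g_cJ_c$ in degrees below $2d$.

We now replace $Z$ by finitely many points. Call a closed point of $Z\cap\{s\ne0\}$ *small* if it lies on a zero-dimensional complete intersection of a hyperplane and three hypersurfaces of degree at most $m'$. Forms of degree $3m'$ surject onto the residue field of a small point. All isolated points of $Z$ are small. Hyperplane sections show that small points are dense in $Y_0$.

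Choose a minimal finite set $X$ of small points with $I(X)_N=I(Z)_N$. Multiplying by powers of $s$ shows that the two ideals agree in all degrees up to $N$. By minimality, each point of $X$ is separated from the others by a form of degree $N$. So forms of degree $N+3m'$ surject onto the ring of functions on $X$.

Put $S=Q/I(X)$ and $R=S/sS$. Then $R$ vanishes in degrees above $N+3m'$. Our choices of $r$ and $m$ give
$$N+3m'+4<3d.\tag{4}$$

### 3.3. The Koszul homology

Let $K$ be the Koszul complex on $x,y,z,w$ over $\bar Q=k[x,y,z,w]$, and put $H=H(K\otimes R)$. We call the internal degree the *weight*.

**Proposition 5.** *The augmented dg algebra $K\otimes R$ is quasi-isomorphic to $H$. Moreover*
$$H=k\oplus V_0\oplus V'\oplus D,$$
*where $V_0=E_1\oplus E_2\oplus E_3$ lies in homological degree $2$, and $D=\mathcal E/U$ lies in degree $4$. The only nonzero products in $H_+$ are given by the natural maps $E_c\otimes E_{c'}\to D$ for $c\ne c'$.*

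*Proof.* The $g_c$ remain a regular sequence modulo $s$. So in degrees below $2d$, the ideal of $R$ is the direct sum $\bigoplus g_c\bar J_c$. Hence the part of $H_+$ of weight below $2d$ is
$$\bigoplus_cg_c\,H_+(K\otimes\bar Q/\bar J_c).$$

By (4), all of $H_+$ has weight strictly between $d$ and $3d$. Classes of weight at least $2d$ therefore annihilate $H_+$. For the same reason, all operations of arity at least $3$ vanish in the weight-graded $A_\infty$-structure that Kadeishvili's theorem [Ka] puts on $H_+$. This proves the first assertion.

Take cycles $\zeta$ over $\bar Q/\bar J_c$ and $\zeta'$ over $\bar Q/\bar J_{c'}$. Suppose first that $c=c'$. Then $g_c\zeta\zeta'$ is a boundary, since $g_c$ kills Koszul homology. So $[g_c\zeta][g_c\zeta']=0$.

Suppose now that $c\ne c'$. Multiplication by $g_cg_{c'}$ gives a map $\bar Q/(\bar J_c^++\bar J_{c'}^+)\to R$. So the product $[g_c\zeta][g_{c'}\zeta']$ depends only on the classes of $\zeta$ and $\zeta'$ modulo $\bar J_c^+$ and $\bar J_{c'}^+$.

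Only $H_1$ and $H_2$ occur in $H_+(K\otimes\bar Q/\bar J_c)$. Reduction modulo $\bar J^+_c$ kills $H_1$, because the source has weight $2n+1$ and the target has weight $2n$. Write $d\ell$ for the element of $K_1$ with boundary the linear form $\ell$. A basis of $H_2$ is given by $q\,du_c\wedge dv_c$, where $q$ runs over the monomials of degree $2n$ in $u_c,v_c$. Only the basis monomials of $E_c$ survive the reduction.

For $q\in E_c$ and $q'\in E_{c'}$, the product of the corresponding classes is
$$g_cg_{c'}qq'\;dx\wedge dy\wedge dz\wedge dw.$$
There are no boundaries in homological degree $4$. So it remains to decide when a form $F_h=\sum g_cg_{c'}h_{cc'}$, with $h=(h_{cc'})\in\mathcal E$, vanishes in $R$.

This happens exactly when $F_h-sF\in I(Z)$ for some form $F$ of degree $N-1$. Since $F_h\in I(Y)$, this means that $F\in I(Y)_{N-1}$ and $F=F_h$ on $X_*$. By (3), the restriction of $I(Y)_{N-1}$ to $X_*$ is $\mathcal L+\langle h_1,\dots,h_{r-1}\rangle$. So the condition is $h\in U$. ∎

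### 3.4. The quadratic dual

Put $V=V_0\oplus V'$, and grade $H=k\oplus V\oplus D$ by word length. Below, a graded vector space also stands for its generating series in $t$ by homological degree.

The quadratic dual of $H$ is the free product $B=B_0*k\langle V'^*\rangle$. A generator dual to a class of homological degree $i$ has degree $i+1$. The algebra $B_0$ has generators $a_i,b_i,c_i$ of degree $3$, dual to $\alpha_i,\beta_i,\gamma_i$. Writing $[y,y']=yy'+y'y$, its relations are
$$[a_i,b_j],\qquad[a_i,c_j]-[b_j,c_i],\qquad\sum\lambda_{ij}[a_i,c_j]\quad(\lambda\in\mathcal R).$$
This way of encoding $\Gamma$ in a Hopf algebra goes back to Anick [An]; see also [AG].

**Lemma 6.** *We have $1/B_0(t)=(1-nt^3)^2(2-\Gamma(t^3))$. Moreover $\operatorname{Ext}^i_{B_0}(k,B_0)=0$ for $i=0,1$.*

*Proof.* Let $C=k\langle a_i,b_j\rangle/([a_i,b_j])$, the graded tensor product of two free algebras. It acts on $\Gamma_+$ by
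$$a_i\cdot y=\xi_iy,\qquad b_j\cdot y=(-1)^{\deg y-1}y\xi_j.$$
As a $C$-module, $\Gamma_+$ is presented by the generators $c_i=\xi_i$ and the relations $a_i\cdot c_j=b_j\cdot c_i$ and $\sum\lambda_{ij}a_i\cdot c_j=0$. Indeed, the first relations eliminate the $b_j$ and present $k\langle\xi_1,\dots,\xi_n\rangle_+$. The others then generate the defining ideal of $\Gamma$.

Hence $B_0$ is the smash product of the tensor algebra $T(\Gamma_+)$ with $C$, where $a_i$ and $b_j$ act as odd derivations. This gives the Hilbert series. It also shows that $B_0$ is a free $C$-module.

By the Künneth formula, $\operatorname{Ext}^i_C(k,C)=0$ for $i=0,1$. In particular $\operatorname{Hom}_{B_0}(k,B_0)=0$.

Represent a class in $\operatorname{Ext}^1_{B_0}(k,B_0)$ by a left-linear map $f:(B_0)_+\to B_0$. Since $\operatorname{Ext}^1_C(k,B_0)=0$, we may assume $f(C_+)=0$. Applying $f$ to the relation $[a_j,c_j]=[b_j,c_j]$ gives $(a_j-b_j)f(c_j)=0$. Left multiplication by $a_j-b_j$ is injective on $C$, as one sees from the terms of highest degree in the $a_i$. So $f(c_j)=0$, and $f=0$. The same argument applies to right modules. ∎

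### 3.5. Poincaré series over $H$

The next calculation follows Löfwall [Lö]. Let $M=M_0\oplus M_1\oplus M_2$ be a finite word-graded $H$-module generated by $M_0$. Put $h_M=M_0-tM_1+t^2M_2$. Let $L_i$ be the part of $\operatorname{Tor}_i^H(k,M)$ of word degree $i$, and put $L_M=\sum t^iL_i$.

The first syzygy of $M$ lies in word degrees $1$ and $2$. It is therefore the direct sum of a module generated in degree $1$ and of copies of $k$. Repeat this with the first summand. A dimension count shows that the copies of $k$ split off at step $i\geq0$ are counted by $DL_i-VL_{i+1}+L_{i+2}$, less $M_2$ when $i=0$. Summing,
$$P^H_M=L_M+t^{-1}(h_HL_M-h_M)P_H.$$

The diagonal Ext algebra is $B$. The diagonal Ext module of $M$ is the cokernel of $B\otimes M_1^*\to B\otimes M_0^*$ [PP, Ch. 1, §3]. Taking first $M=k$ and then a general $M$, we obtain
$$\frac1{P_H}=\frac{1+t^{-1}}{B(t)}-\frac{h_H}t,\qquad\qquad\frac{P^H_M}{P_H}=(1+t^{-1})\frac{L_M}{B(t)}-\frac{h_M}t.\tag{5}$$
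Since $1/B(t)=1/B_0(t)-tV'$, Lemma 6 shows that
$$1/P_H+\Phi\ \text{ is a polynomial.}\tag{6}$$

**Lemma 7.** *For $H^*=\operatorname{Hom}_k(H,k)$, the ratio $P^H_{H^*}/P_H$ is a Laurent polynomial.*

*Proof.* No nonzero element of $V_0$ annihilates $V_0$. This holds because $U$ has no component in $E_2\otimes E_3$ and meets $E_1\otimes E_2$ trivially. Hence the submodule $M=D^*\oplus V_0^*\oplus k$ of $H^*$ is generated by $D^*$.

Dualize the quadratic presentation of $k$ over $B_0$. By Lemma 6, the resulting sequence
$$0\to B_0\to B_0\otimes V_0\to B_0\otimes D$$
is exact. Since $B$ is free over $B_0$, this gives $L_M=B(t)h_M$. By (5), $P^H_M=h_MP_H$.

The module $H^*$ is minimally generated by $D^*\oplus V'^*$. The map $H_+\otimes V'^*\to H^*$ has image in the socle $k$. That socle is the image of an element of $D\otimes D^*$, which $H_+$ kills. So the map lifts $H$-linearly to $H\otimes D^*$. Consequently the first syzygy of $H^*$ is the direct sum of that of $M$ and $H_+\otimes V'^*$. Therefore $P^H_{H^*}=(h_M+V'^*)P_H$. ∎

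### 3.6. The Gorenstein ring

Poincaré and Bass series can be computed over the Koszul dg algebra, and they are invariant under quasi-isomorphisms; see [Av3, §1]. Precisely, Proposition 5 gives $P_R=(1+t)^4P_H$ and $P^R_{\omega_R}=t^4P^H_{H^*}$. Since $s$ is a linear nonzerodivisor on $S$,
$$P_S=(1+t)^5P_H,\qquad P^S_{\omega_S}=t^4P^H_{H^*}.$$
With (6), this proves the assertion about $S$.

The ring $S$ is reduced of dimension one. So $\omega_S$ is, up to shift, a homogeneous ideal $\mathfrak b\subset S_+$. The quotient
$$G=S/s\mathfrak b$$
is artinian Gorenstein [BH, 3.3.18], and it has embedding dimension $5$.

The map $S\to G$ is Golod, by an argument of Levin [Lev]. Let $\mathcal T$ be the acyclic closure of $k$ over $S$, and choose $\sigma\in\mathcal T_1$ with $\partial\sigma=s$. Suppose that $\zeta\in\mathcal T_+$ satisfies $\partial\zeta=sy$ with $y\in\mathfrak b\mathcal T$. Then $y$ is a cycle, so $\zeta-\sigma y$ is a boundary. Thus $H_+(\mathcal T\otimes G)$ is represented by the cycles $\sigma y$, and all products of these are zero.

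The formula for a Golod map gives $P_G=P_S/(1-t^2P^S_{\omega_S})$. Hence
$$\frac{(1+t)^5}{P_G}=\frac1{P_H}-t^6\,\frac{P^H_{H^*}}{P_H}.$$
The last term is a power series, and by Lemma 7 it is a polynomial. With (6), this proves the assertion about $G$.

### 3.7. A transcendental example

In characteristic zero one can take for $\Gamma$ the six-generator algebra of [LLR]. Here is a variant of Shearer's example [Sh] that works over every field:
$$\Gamma=k\langle a,b,b',c\rangle/(ac-ca,\ \ bc-b'a,\ \ b'c-ab,\ \ bb,\ \ b'b).$$

Use the rewriting rules $ac\to ca$, $bc\to b'a$, $b'c\to ab$. For $y\in\{b,b'\}$, right multiplication by $c$ takes $ya^jba^j$ to $ya^jb'a^{j+1}$, and takes that word to $ya^{j+1}ba^{j+1}$. So all these words vanish. Adding them as relations resolves all overlaps.

By the diamond lemma, $\Gamma$ has a basis consisting of the words
$$c^ia^{j_0}y_1a^{j_1}\cdots y_la^{j_l},\qquad y_\nu\in\{b,b'\},\quad j_1\ge\dots\ge j_l\ge0,$$
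in which $j_\nu>j_{\nu+1}$ whenever $\nu\ge1$ and $y_{\nu+1}=b$. Thus
$$\Gamma(t)=\frac1{(1-t)^2}\prod_{j\ge1}\frac{1+t^j}{1-t^j}.$$
As $t\to1^-$, this grows faster than every power of $1/(1-t)$. So it is transcendental, and therefore $P_S$ and $P_G$ are transcendental. ∎

## 4. What remains open

The rings in Theorem A are large, and we have not tried to minimize their embedding dimension. We do not decide whether a Betti sequence can grow faster than every polynomial but subexponentially. Nor do we determine the least number of generators of a symmetric numerical semigroup with an irrational Poincaré series.
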